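# Ramification of Periodic Points and Galois Groups in Families of Rational Maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the family $z^2+c$, loops in parameter space realize every permutation of periodic points that the dynamics permits. We show that this remains asymptotically true in every non-isotrivial algebraic one-parameter family of rational maps of degree $d$ without symmetries. Every point of period $n$ has $d^{\,n-o(n)}$ conjugates, the Galois group contains a product of large alternating groups on the cycles, and the logarithm of its order is asymptotically maximal. For polynomial families with generic behavior at infinity the result is exact: the curve of points of period $n$ is irreducible for all large $n$, and every even permutation of the cycles occurs. The proofs compare two sharp estimates on ramification, one algebraic (Section 4) and one analytic (Section 8).

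## 1. Introduction

Which permutations of the points of period $n$ arise by analytic continuation in a given family of rational maps? For $z^2+c$ the answer is due to Bousch [Bo]; see also Morton and Patel [MP]. Lau and Schleicher obtained it from the combinatorics of the Mandelbrot set and extended it to $z^d+c$; see [Sch], which ends with examples of families where the answer is different. Morton [Mo] proved irreducibility for further polynomial families, assuming that the bifurcation parameters of period $n$ are distinct.

The proofs in [Sch] and [Mo] need to know that cycles which collide are interchanged by a small loop. This is a transversality statement, and an arbitrary curve in moduli space need not satisfy it. In that generality, the strongest published result we know is due to Ji and Xie [JX]. They use equidistribution and bifurcations to show that the gonality of curves of periodic points, and the ratio of their genus to their degree, tend to infinity.

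We determine the exact exponential growth rate of the degrees, the asymptotics of this ratio, and the size of the Galois groups. The results are stated in Section 3. The idea is as follows. Let $L$ be the sum of the canonical heights of the critical points. A curve of periodic points with $D$ sheets has at most about $L\log_d D$ ramification points per sheet (Section 4). On the other hand, each of the $n$ points of the cycle meets the critical set about $L$ times per sheet. Most of these meetings force a ramification point (Sections 7 and 8), and different points of the cycle force different ones (Sections 5 and 6). Hence $\log_d D$ is about $n$.

We do not prove irreducibility for all families, and we do not address the conjecture in [Sch] on Galois groups of centers of hyperbolic components over $\mathbb Q$.

## 2. Background

Let $B$ be a smooth irreducible complex affine curve with function field $K$. A *family* is a map $f\in K(z)$ that specializes to a rational map $f_t$ of degree $d\ge2$ for every $t\in B$. We always assume that $f$ is *non-isotrivial*: it is not conjugate over $\overline K$ to a map with constant coefficients. Periodic points and critical points are taken in $\mathbb P^1(\overline K)$, and periods are exact. The *degree* of $z$ is $[K(z):K]$.

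The places $v$ of $K$ are the points of $B$ and its finitely many punctures, with $|\cdot|_v=e^{-\operatorname{ord}_v}$. Sums over places of finite extensions carry the usual weights. We write $h$ for the height and $\hat h=\lim d^{-j}h\circ f^j=h+O(1)$ for the canonical height. The *critical height* is
$$L:=\sum_c m_c\,\hat h(c),$$
where $c$ runs through the critical points and $m_c$ is the multiplicity. For a finite extension $K'$ of $K$, put
$$\operatorname{ram}K':=\frac1{[K':K]}\sum_{P\text{ over }B}(e_P-1).$$
Let $K^{\rm ur}$ be the maximal extension of $K$ that is unramified over $B$.

We call $f$ *prepared* if it has a homogeneous lift $F$ over $\mathcal O(B)$ with resultant $1$, and if every critical point has a lift $\tilde c\in\mathcal O(B)^2$ with $\tilde c\wedge\tilde c^*=1$ for some $\tilde c^*\in\mathcal O(B)^2$. This can be arranged by extending $K$ and shrinking $B$. We then have a coordinate $u=u_c$ on the sphere, defined by $z=[\tilde c+u\tilde c^*]$. Every periodic point $z$ is given a lift $\tilde z$ that is periodic under $F$; it is unique up to roots of unity.

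Let $G_t=\lim d^{-j}\log\|F_t^j\|$, and let $T=dd^cG$ be the Green current on $B\times\mathbb P^1$, where $dd^c\log|z|=\delta_0$. Its slices are the measures of maximal entropy $\mu_t$. A marked point $a\colon B\to\mathbb P^1$ has the *bifurcation measure* $\mu_a=a^*T$, and $\mu_{f(a)}=d\cdot\mu_a$.

**2.1. Theorem (Heights and Bifurcations).**
1. *We have $\hat h(a)=0$ if and only if $a$ is preperiodic* [Ba2, De2].
2. *We have $\mu_a(B)=\hat h(a)$* [GV].
3. *If $f$ is not a flexible Lattès family, then $L>0$* [McM, De2].
4. *In that case, the gonalities of distinct irreducible curves of periodic points tend to infinity* [JX, Theorem 1.2]*. Hence so do their degrees.*

We also need some standard potential theory. All constants are uniform for $t$ in a compact set $\Omega\subset B$. The letters $C$ and $\gamma$ denote large and small positive constants that may change from line to line. We use the spherical metric on $\mathbb P^1$ and a smooth metric, with area form $dA$, on the completion of $B$.

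The function $G$ is locally Hölder continuous in all variables, say with exponent $\alpha$. Thus $\mu_t$ and $\mu_a$ give mass at most $Cr^\alpha$ to disks of radius $r$. Consequently, compact families of subharmonic functions are uniformly exponentially integrable for these measures.

Put $g_t(z,w)=-\log|Z\wedge W|$, where $Z,W$ are lifts on which $G_t$ vanishes. Then $\int g_t(z,\cdot)\,d\mu_t=0$ [De1]. For any $N\geq2$ points and any Lipschitz function $\xi$, we have [FR]
$$\Big|\frac1N\sum_i\xi(z_i)-\int\xi\,d\mu_t\Big|^2\le C\|\xi\|_{\rm Lip}^2\Big(\frac1{N^2}\sum_{i\ne j}g_t(z_i,z_j)+\frac{C\log N}N\Big).\tag{1}$$

Let $\xi\ge0$ be a test function supported in $\Omega\times\mathbb P^1$, let $V$ be a holomorphic curve without boundary in its support, and let $\omega$ be the product Kähler form. Smoothing $G$ at scale $\rho<1$ and integrating by parts gives
$$\int_V\xi\,T\le C\rho^\alpha\int_V|dd^c\xi|+C\rho^{\alpha-2}\int_V\xi\,\omega.\tag{2}$$

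The following kind of basis was used by Baker [Ba1].

**2.2. Lemma (A Dynamical Basis).** *The products $M\cdot(M'\circ F)$, where $M$ and $M'$ are monomials of degrees $d-1$ and $s-1$, form a basis of the binary forms of degree $sd-1$. Its determinant with respect to the monomial basis is $\pm1$.*

PROOF. If the resultant is non-zero, the polynomial ring is free over the ring generated by the components of $F$. The generators have degrees at most $2d-2$, and those of degree $d-1$ span all forms of that degree. So the products form a basis, and the determinant is a constant times a power of the resultant. The map $(X^d,Y^d)$ shows that the constant is $\pm1$. ∎

## 3. Galois Groups of Periodic Points

**3.1. Definition (Asymmetric Family).** *A family is* asymmetric *if every irreducible curve in $\mathbb P^1\times\mathbb P^1$ over $\overline K$ that is periodic under $f\times f$ is horizontal, vertical, or of the form $y=f^s(x)$ or $x=f^s(y)$ with $s\ge0$.*

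Lattès families are not asymmetric. By Medvedev and Scanlon [MS], the other periodic curves of a non-isotrivial polynomial are graphs, or transposed graphs, of polynomials that commute with an iterate. For $d\ge4$, all rational maps outside a proper subvariety are asymmetric [Pa2, Theorem 1.6].

**3.2. Theorem (Degrees of Periodic Points).** *Let $f$ be an asymmetric family and fix $r\ge1$. If $z^1,\dots,z^r$ have period $n$ and lie on distinct cycles, then*
$$[K(z^1,\dots,z^r):K]\ \ge\ [K^{\rm ur}(z^1,\dots,z^r):K^{\rm ur}]\ \ge\ d^{\,rn-o(n)},$$
*uniformly in the points. Moreover, an irreducible curve of points of period $n$ with degree $D$ has genus $(\tfrac12+o(1))\,LnD$.*

Let $G_n$ be the Galois group of the points of period $n$ over $K$; equivalently, it is their monodromy group. If there are $N_n\sim d^n/n$ cycles, then $G_n$ lies in the centralizer $(\mathbb Z/n)\wr S_{N_n}$ of the dynamics. The logarithm of the order of this centralizer is asymptotic to $d^n\log d$.

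**3.3. Theorem (Galois Groups Are Asymptotically Maximal).** *Let $f$ be an asymmetric family. For large $n$, the cycles of period $n$ split into classes $O_i$, each of size $d^{\,n-o(n)}$, such that the group induced by $G_n$ on the cycles contains $\prod_i\operatorname{Alt}(O_i)$. In particular,*
$$\log|G_n|\sim d^n\log d .$$

Now let $f=z^d+a_2z^{d-2}+\dots+a_d$ with $a_i\in K$, not all constant. Put $\rho_v=\max_i|a_i|_v^{1/i}$, and let the punctures of $B$ be the places with $\rho_v>1$. We call $f$ *separated at infinity* if $|\operatorname{disc}f|_v=\rho_v^{d(d-1)}$ at every puncture. This says that the roots of $f_t$, suitably rescaled, have $d$ distinct limits. It is the generic situation: the curve only has to avoid a subset of codimension two in the weighted projective completion of parameter space.

**3.4. Theorem (Irreducibility).** *Suppose $f$ is separated at infinity and is not of the form $z\,P(z^k)$ with $k\ge2$. Then for all large $n$, the curve of points of period $n$ is irreducible, and $G_n$ induces the alternating or symmetric group on the cycles.*

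REMARK. Some hypotheses are necessary. For $z^3+tz$ and even $n$, the equation $f^{n/2}(z)=-z$ has solutions of period $n$ and degree at most $3^{n/2}$. For $z(z+t)^2$, which has a double root, we have $f^n(z)-z=z(R_n-1)(R_n+1)$ for a polynomial $R_n$.

The proofs are given in Section 9. In Sections 4–8 the family is prepared.

## 4. An Upper Bound on Ramification

**4.1. Proposition (Ramification Is Bounded by the Degree).** *For every $\varepsilon>0$ there is a $C$ with the following property. If $K_1/K$ is finite and the periodic point $z$ has degree $D$ over $K_1$, then*
$$\operatorname{ram}K_1(z)\le\operatorname{ram}K_1+(L+\varepsilon)\log_dD+C.$$

PROOF. Let $z_1,\dots,z_D$ be the conjugates. Periodic lifts have norm $1$ at places in $B$, and norm bounded above and below at the punctures. At a ramification point of index $e_P$, there are $e_P$ conjugates that agree to order at least $1/e_P$. With the product formula, this gives
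$$D\,(\operatorname{ram}K_1(z)-\operatorname{ram}K_1)\le-\sum_{v\in B}\sum_{i\ne j}\log|\tilde z_i\wedge\tilde z_j|_v=\sum_{v\notin B}\sum_{i\ne j}\log|\tilde z_i\wedge\tilde z_j|_v.\tag{3}$$
This settles bounded $D$. Otherwise choose $m$ and $s$ with $1/\varepsilon\le s\le 2d/\varepsilon$ and $sd^m\le D<(s+1)d^m$. We claim that for any $sd^m$ distinct periodic points, the last sum in (3) is at most $sd^m(mL+Cs)$. Averaging over subsets and adjusting $\varepsilon$ then proves the proposition.

Fix a puncture $v$. Choose $y\in\mathbb C$ whose residue class contains no periodic and no postcritical point, and put $Y=(y,1)$. Let $X_1,\dots,X_{d^m}$ be lifts of the points $x_i\in f^{-m}(y)$ with $F^m(X_i)=Y$. Then
$$F^m(Z)\wedge Y=\kappa\prod_i(Z\wedge X_i),$$
and $|\kappa|=1$ because the resultant is $1$. Differentiating at $X_i$ gives
$$J_i:=\prod_{j\ne i}|X_i\wedge X_j|=|\det DF^m(X_i)|.$$
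Write $\det DF^m(Z)=\prod Z\wedge\tilde x$, where $\tilde x$ runs through lifts of the critical points of $f^m$. By the choice of $y$,
$$\sum_i\log J_i=\sum_{\tilde x}\log\|F^m(\tilde x)\|=d^m\Big(\sum_{\tilde x}G_v(\tilde x)+O(1)\Big),$$
where $G_v$ is the $v$-adic escape rate. The sum over all punctures is $d^m(mL+O(1))$, since $f^m$ has critical height $mL$.

Let $\Pi_i$ be the forms of degree $d^m-1$ with $\Pi_i(X_j)=\delta_{ij}$. For periodic $z$, the factorization above gives $|\Pi_i(\tilde z)|\le C/(J_i\operatorname{dist}(z,x_i))$.

The residue characteristic is $0$, so unramified covers of an open disk are trivial. Hence there is an analytic map $\psi$ on $|w|<1$ with $F^m(\psi(w))=(y+w,1)$ and $\psi(0)=X_i$. Its norm is bounded above and below independently of $m$, and $|\psi(0)\wedge\psi'(0)|=1/J_i$. So a disk $|w|<1/C$ is mapped into one residue class, and its image contains the disk of radius $1/(C'J_i)$ around $x_i$. This image contains no periodic point. Therefore $|\Pi_i(\tilde z)|\le C$.

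Now evaluate the forms $\Pi_i\cdot(M'\circ F^m)$, with $M'$ a monomial of degree $s-1$, at our $sd^m$ periodic lifts. The entries are at most $C^s$, so the determinant is at most $C^{s^2d^m}$. By Lemma 2.2 for $F^m$, the square of its absolute value equals $\prod_{i\ne j}|\tilde z_i\wedge\tilde z_j|\big/\prod_iJ_i^{\,s}$. The claim follows. ∎

## 5. Algebraic Relations Between Periodic Points

**5.1. Definition (Independent Points).** *Two periodic points $z,w$ are* $q$-independent *if $(z,w)$ lies on no curve over $K$ of bidegree at most $(q^5,q^5)$.*

The points $z$ and $f^s(z)$ are dependent for small $s$. We show that there are few other dependent pairs. For related results on curves and iterates, see [Pa1]. In this section $f$ is asymmetric, and constants depend only on $f$.

**5.2. Lemma (Curves Whose Degrees Do Not Grow).** *There is an $M$ with the following property. Let $E\ge2$ and $a,b\ge M\log E$. Let $\Gamma$ be an irreducible curve over $\overline K$, neither horizontal nor vertical. Suppose that $\Gamma$ and $\Gamma'=(f^a\times f^b)(\Gamma)$ have bidegree at most $(E,E)$, and that $\Gamma'$ contains more than $2E^2$ pairs of periodic points. Then every pair $(z,w)\in\Gamma$ of periodic points satisfies $w=f^s(z)$ or $z=f^s(w)$ with $0\le s\le M\log E$.*

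PROOF. Let $\pi$ be the induced map of normalizations. Denote the coordinate functions by $x,y$ and $x',y'$, and their degrees by $p_x,p_y$ and $p'_x,p'_y$. Each of $x,y$ has total ramification at most $4E^2$. Fix a critical point $c$ with $\hat h(c)>0$. An orbit ending at $c$ meets each critical point at most once, so $f^{-m}(c)$ has at least $d^m/C$ points.

*Ramification of $\pi$.* Let $v=f^l(c)$ with $a/2\le l\le a$. A relation $f^{j}(c')=v$ with $c'$ critical forces $j\ge l-C$. So the ramification of $f^a$ over $v$ is at most $Cd^{a-l}$. Counting the preimages of $v$ under $x'\circ\pi=f^a\circ x$ gives
$$1-\#x'^{-1}(v)/p'_x\le Cd^{-l}+4E^2d^{-a}<1/E.$$
Thus $x'$ is unramified over $v$. It follows that $\pi$ is ramified at every point $Q$ with $f^m(x(Q))=c$ and $m\le a/2$. There are more than $2E^2$ such points, so $\Gamma'$ has genus $0$ by Riemann–Hurwitz.

*Heights.* The equation of $\Gamma'$ is determined by $2E^2+1$ points of bounded height, so its height $\eta$ is at most $CE^3$. We claim that on $\Gamma'$,
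$$|h(x')/p'_x-h(y')/p'_y|\le3\eta.\tag{4}$$
After a base change, the given point is a section of a regular semistable model on which $x'$ and $y'$ are morphisms. Their fiber classes $X,Y$ satisfy $X^2=Y^2=0$ and $X\cdot Y=\eta$. In genus $0$, the class $\Delta=p'_yX-p'_xY$ is represented by a vertical divisor. Then $-\Delta^2=2p'_xp'_y\eta$ is the sum of the squared differences of its integer coefficients across the nodes. So it bounds the sum, over all fibers, of the oscillation of these coefficients. Hence the degree of $\Delta$ on the section differs from $\Delta\cdot X/p'_x=-\eta$ by at most $2p'_xp'_y\eta$. This gives (4).

Apply (4) to $\pi(Q)$, where $f^m(x(Q))=c$ and $m\le a/2$. Since $d^{a-m}\hat h(c)$ is much greater than $E^4$, we find that $\hat h(y(Q))$ is comparable to $d^{-m}p_y/p_x$. Unless $Q$ is a critical point of $y$, the point $y(Q)$ is critical for $f^b$. It then reaches a critical point after $m+\log_d(p_x/p_y)+O(1)$ steps. So there are an integer $s_1=\log_d(p_x/p_y)+O(1)$ and a finite set $\Sigma$, the latter depending only on $f$, such that
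$$f^m(x(Q))=c\ \Longrightarrow\ f^{m+s_1}(y(Q))\in\Sigma\qquad(a/8\le m\le a/2),$$
with at most $4E^2$ exceptions.

*Finitely many images.* For $a/8\le m\le a/4$, let $\Gamma_m=(f^m\times f^{m+s_1})(\Gamma)$. Its two degrees are comparable; let $p$ be the degree of its first projection. For $l\le a/4$, the curve $\Gamma_m$ has between $d^lp/C$ and $d^lp$ branches through the set $\Sigma_l=f^{-l}(c)\times f^{-l}(\Sigma)$. These sets are disjoint, and $\Sigma_l$ has at most $Cd^{2l}$ points. Let $\beta$ denote the number of branches at a point. The genus formula and the Cauchy–Schwarz inequality give
$$Cp^2\ \ge\ \sum_{l\le l_0}\sum_{\Sigma_l}\beta(\beta-1)\ \ge\ l_0p^2/C-2d^{l_0}p.$$
Taking $l_0$ large and fixed, we see that $p$ is bounded. Since $\Gamma_m$ contains at least $d^l/C$ points of $\Sigma_l$, Bézout's theorem, for a large fixed $l$, confines $\Gamma_m$ to a finite list of curves depending only on $f$.

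If $M$ is large, two of the $\Gamma_m$ coincide, so one of them is periodic under $f\times f$. By asymmetry it is the graph, or transposed graph, of a bounded iterate. The lemma follows because $f$ is bijective on periodic points. ∎

**5.3. Corollary (Most Points Are Independent).** *Let $z^1,\dots,z^r$ be periodic points of degree at least $e^\ell$, and let $2\le q\le e^{\ell/100}$. From the list of points $f^i(z^a)$ with $0\le i\le3\ell$, one can delete $O(r^2\log q)$ entries so that for any two remaining ones, either they are $q$-independent or one maps to the other in at most $5M\log q$ steps.*

PROOF. Put $E=q^5$. For fixed $a,b$, divide the index pairs $(i,j)$ into boundedly many squares of side at most $\ell/(3\log d)$. Suppose $(i,j)$ and $(i',j')$ lie in one square and both give dependent pairs of points. Take $K$-irreducible curves of bidegree at most $(E,E)$ through these pairs, and push both forward to the index $(\max(i,i'),\max(j,j'))$. The images share at least $e^\ell$ points, so they coincide by Bézout's theorem. Comparing the ratios of their two degrees gives $|(i'-i)-(j'-j)|\le3\log E$.

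If $i'-i\ge(M+3)\log E$, then Lemma 5.2 applies to a geometric component through the first pair. So in each square, the first indices of the pairs that violate the assertion lie in an interval of length $O(\log E)$. Delete these. ∎

## 6. Equidistribution of Points and of Pairs

Consider a sequence of finite sets $Z$ of periodic points, and numbers $\ell\to\infty$, such that $|Z|\le\ell^2$ and every point of $Z$ has degree at least $e^\ell$. Let $A\to B$ be the branched cover with function field $K(Z)$. **All integrals over $A$ are divided by its degree.** We write $P_t$ for the uniform probability measure on the sheets over $t$.

We may apply an automorphism of $\mathbb C$ to $f$. We may also apply to each $Z$ an automorphism that fixes a field of definition of $f$. This changes no degrees, heights, ramification or independence. We call such a change, combined with passing to a subsequence, a *conjugation*.

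For $q=d^m$, iterating Lemma 2.2 gives a basis $b_1,\dots,b_q$ of the forms of degree $q-1$, with determinant $\pm1$. Each $b_i(X)$ is a monomial of degree $(d-1)m$ in the coordinates of $X,F(X),\dots,F^{m-1}(X)$. So $|b_i|\le q^C$ on $\{G_t=0\}$. For every such $q\le e^\ell$ we define two kinds of subharmonic functions $w$ on $B$.

- For $z\in Z$, average $\log|\det(b_i(\tilde z_j))|$ over all $q$-tuples of distinct conjugates of $z$. The *size* of this function is $q\log q$.
- For a $q$-independent pair $z,z'\in Z$ with $100\le q\le e^{\ell/10}$, consider the determinants $\Theta=\det(b_i(\tilde z_k)b_j(\tilde z'_k))$ for $q^2$-tuples of conjugates of $(z,z')$. Average $\log|\Theta|$ over the tuples with $\Theta\not\equiv0$. The size is $q^2\log q$.

In the second case, at least $9/10$ of all tuples have $\Theta\not\equiv0$. For this it suffices that no curve of bidegree less than $(q,q)$ contains more than the fraction $1/(10q^2)$ of the conjugates. Otherwise some component would contain the fraction $1/(20q^3)$. Its Galois conjugates meet pairwise in at most $2q^2$ points, and there are at least $q^{10}$ conjugate pairs. So it would have at most $40q^3$ conjugates, and their union would contradict independence.

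The next lemma uses the product formula for finitely generated fields, as in Moriwaki [Mw].

**6.1. Lemma (The Determinants Are Not Small).** *After a conjugation, all these functions satisfy $\int_\Omega|w|\,dA\le C_\Omega\,\ell^7\operatorname{size}(w)$ for every compact $\Omega\subset B$.*

PROOF. Let $k_0$ be a finitely generated field of definition, with transcendence basis $\mathbf s$. Let $t$ be a non-constant function on $B$ over $k_0$. Since the resultant is $1$, periodic lifts are bounded at every absolute value by a fixed polynomial in $\|F\|$. So there is a non-zero $Q\in\mathbb Z[\mathbf s,t]$ such that all $Q\tilde z$ are integral over $\mathbb Z[\mathbf s,t]$, and uniformly bounded over the unit torus.

Multiply one of our non-zero determinants by $Q^{C\operatorname{size}}$. Its norm becomes a non-zero integer polynomial, whose Mahler measure is at least $1$. Therefore the negative part of $w$, averaged over the torus and over all conjugates, is at most $C\operatorname{size}(w)$.

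There are $O(\ell^5)$ functions $w$. Pass to a subsequence with $\sum\ell^{-2}<\infty$. By the Markov inequality and the Borel–Cantelli lemma, almost every point $\mathbf s'$ of the torus has the following property for all large $\ell$: the sum of the negative parts of the $w/\operatorname{size}(w)$, averaged over $|t|=1$ and over conjugates, is at most $\ell^7$. Choose such an $\mathbf s'$ with algebraically independent coordinates, and an embedding of $k_0$ over it. For each $Z$, some extension of this embedding makes the average over $|t|=1$ at most $C\ell^7$.

Thus $w\ge-C\ell^7\operatorname{size}(w)$ somewhere on a fixed compact arc. Also $w\le C\operatorname{size}(w)$ on compact sets. The lemma follows from subharmonicity. ∎

From now on we assume this conclusion. Write $E^r$ for the $r$-neighborhood of a set $E$. For a fixed map over a number field, estimates related to the following ones are due to Favre and Rivera-Letelier [FR] and Yap [Ya].

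**6.2. Proposition (Equidistribution).** *Let $\Omega\subset B$ be compact and let $\ell$ be large.*

*(a) For $z\in Z$ there is a function $\epsilon(t)$ with $\int_\Omega\epsilon\,dA\le e^{-\gamma\ell}$ such that*
$$\Big|\int\xi(z)\,dP_t-\int\xi\,d\mu_t\Big|\le\epsilon(t)\|\xi\|_{\rm Lip}$$
*for all Lipschitz $\xi$. Moreover, every smooth $(1,1)$-form $\beta$ supported in $\Omega\times\mathbb P^1$ satisfies*
$$\Big|\int_A(t,z)^*\beta-\int\beta\wedge T\Big|\le e^{-\gamma\ell}\|\beta\|_{C^2}.$$

*(b) Let $z,z'\in Z$ be $q$-independent, where $q$ is a power of $d$ and $\ell^{1/4}\le\log q\le\ell/10$. Put $r=q^{-1/10}$. For $t\in\Omega$ outside a set of area $q^{-1/20}$, all compact sets $E,E'$ satisfy*
$$P_t(z\in E,\ z'\in E')\le\mu_t(E^r)\,\mu_t(E'^r)+10r.$$

PROOF. (a) The determinants of the first kind are Vandermonde determinants. Taking $q$ maximal, Lemma 6.1 shows that the mean of $g_t$ over pairs of distinct conjugates has $L^1$-norm $O(\ell^8e^{-\ell})$. Now (1) gives the first claim.

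The function $\upsilon=-\int g_t(\cdot,z)\,dP_t$ is a potential for the difference between the normalized curve of $z$ and $T$. The integral of $g_t$ against a bounded density is a Hölder function with $\mu_t$-mean zero. So the first claim gives $\|\upsilon(t,\cdot)\|_{L^1}\le C\epsilon(t)^\alpha$, and the second claim follows.

(b) Fix $t$ and $E$, and put $k=\lceil q(\mu_t(E^r)+r)\rceil$. We first show that after a unitary change of the basis $(b_i)$, all but $k$ of its elements are at most $e^{-\sqrt q}$ on $E$. Here forms are evaluated on lifts with $G_t=0$, and we may assume $k<q$.

Choose $z_1,\dots,z_k\in E$ successively so that the vector $(b_i(z_j))_i$ has maximal distance $a_j$ from the span of the previous vectors. The $a_j$ decrease, so it suffices to bound $a_k$. Since $g_t$ has mean zero, some $q$ points of the sphere have determinant at least $1$. By Laplace expansion, $q-k$ of them complete $z_1,\dots,z_k$ to a tuple with determinant at least $a_k^k\,q^{-Cq}$. This tuple has too many points in $E$. By (1), its determinant is at most $\exp(-\gamma r^4q^2)$. Hence $a_k\le e^{-\sqrt q}$.

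Do the same for $E'$, with a number $k'$. Suppose $P_t(z\in E,z'\in E')>kk'/q^2+2r$. By Chebyshev's inequality, most $q^2$-tuples then have at least $kk'+rq^2$ entries in $E\times E'$. For these tuples every term of $\Theta(t)$ has at least $rq^2$ small factors, so
$$\log|\Theta(t)|\le Cq^2\log q-q^{2.4}.$$
This forces $w(t)<-q^{2.1}$. By Lemma 6.1, such parameters have area at most $q^{-1/20}$. ∎

## 7. Critical Orbits at Typical Parameters

For a critical point $c$ and $|s|\le1$, let $a_s$ be the marked point $u_c=s$. The next lemma is a quantitative relative of the main result of [DGV]. Its proof counts inverse branches as in [BD] and estimates the remainder as in [Du].

**7.1. Lemma (Expansion in the Parameter).** *Let $\varphi_j(t)=f_t^j(a_s(t))$. Uniformly in $s$, $j$ and $\eta$,*
$$\mu_{a_s}\{t\in\Omega:\|\varphi_j'(t)\|<d^{j/8}\}\le Ce^{-\gamma j},$$
$$\mu_{a_s}\{t\in\Omega:\operatorname{dist}(\varphi_j,\operatorname{Crit}f_t)<\eta\}\le C(e^{-\gamma j}+\eta^\gamma).$$

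PROOF. The map $\varphi_j$ has degree $O(d^j)$, and $T$ restricts to $d^j\mu_{a_s}$ on its graph.

Put $r=d^{-j/20}$. Cover the sphere by $O(r^{-2})$ disks $U$ of radius $r$ such that the disks $4U$ have bounded overlap. Call a component of $\varphi_j^{-1}(4U)$ *good* if it is mapped univalently and has area at most $d^{-j/2}$. On good components, over $2U$, we have $\|\varphi_j'\|\ge rd^{j/4}/C\ge d^{j/8}$ for large $j$.

The total degree of the other components, summed over all $U$, is $O(d^j)$. Indeed, Riemann–Hurwitz accounts for the non-univalent ones, and there are $O(r^{-2}d^{j/2})$ of large area. So their graphs have total area $O(r^2d^j+1)$. By (2) with $\rho=r$, their parts over the disks $U$ have $\mu_{a_s}$-measure $O(r^\alpha+r^{-2}d^{-j})$ in $\Omega$. (If $\varphi_j$ is constant, then $\mu_{a_s}(\Omega)=O(d^{-j})$.)

For the second estimate, use a cutoff $\xi$ at scale $\eta$ in the coordinate $u_{c'}$. On the graph, $\int|dd^c\xi|\le Cd^j$ and $\int\xi\,\omega\le C(1+\eta^2d^j)$. Now optimize $\rho$ in (2). ∎

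Call $c$ *free* if it is not preperiodic and no $f^j(c)$ with $j\ge1$ is critical. A free critical orbit may still come very close to a critical point at some parameters. Theorem 3.4 requires a precise bound on how often this happens.

**7.2. Lemma (Close Approaches Are Rare).** *Let $c$ be free and let $\delta>0$. As $S\to\infty$, the parameters $t\in\Omega$ with*
$$\sum_{0\le j<S^{1/3}}\ \sum_{c':\,(j,c')\ne(0,c)}\log^+\frac1{\operatorname{dist}(f_t^j(c),c')}>\delta S$$
*have $\mu_c$-measure $o(1/S)$.*

PROOF. Fix $c'$ and write $h_j=-\log\operatorname{dist}(f^j(c),c')$, using a chordal distance bounded by $1$. Where $h_j>x/2$, the measure $d^j\mu_c-\mu_{c'}$ has a potential of size $O(e^{-\alpha x/2})$. Testing against a cutoff as in the previous proof gives
$$\mu_c\{h_j>x\}\le d^{-j}\mu_{c'}\{h_j>x/2\}+Ce^{-\gamma x},\tag{5}$$
with a slightly larger compact set on the right.

The functions $w_j=-d^{-j}h_j\le0$ are subharmonic up to uniformly convergent continuous terms. Suppose $f^j(c)\to c'$ locally uniformly on an open set, along a subsequence. Then $d^j\mu_c\to\mu_{c'}$ there, so both $\mu_c$ and $\mu_{c'}$ vanish on that set. In particular, no subsequence of $w_j$ tends to $-\infty$, and the family is relatively compact in $L^1_{\rm loc}$. Hence
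$$\mu_{c'}\{h_j>yd^j\}\le Ce^{-\gamma y}.$$
By Hartogs' lemma, the same observation shows that $\mu_{c'}$ vanishes on $\{w<0\}$ for every limit $w$. Since $\mu_{c'}$ has continuous potential, $\mu_{c'}\{h_j>yd^j\}\to0$ for every fixed $y>0$.

Write $j=\lfloor\log_dS\rfloor+i$ and put $x_j=\delta'2^{-|i|/2}S+\sqrt S$, where $\delta'=\delta/(20d)$. At the parameters in question, $h_j>x_j$ for some $j$ and $c'$. We have
$$S\,d^{-j}\mu_{c'}\{h_j>x_j/2\}\le Cd^{-i}\exp(-\gamma\delta'2^{-|i|/2}d^{-i}).$$
The right side is summable over $i\in\mathbb Z$, and the left side tends to $0$ for fixed $i$. So (5) and dominated convergence prove the lemma. ∎

## 8. A Lower Bound on Ramification

We keep the setting of Section 6. The following is the main step.

**8.1. Proposition (Ramification Adds Up).** *Fix a compact set $\Omega_0\subset B$ and a constant $C_0$. There is a $C_1$ with the following property. Let $q$ be a power of $d$, and suppose that*
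$$S\ge\ell^{1/4}\qquad\text{and}\qquad C_1S\le\log q\le\ell/C_1.$$
*Suppose that for any two distinct points of $Z$, either they are $q$-independent or one maps to the other in at most $C_0\log q$ steps. Then*
$$\operatorname{ram}K(Z)\ \ge\ |Z|\Big(\sum_{c\text{ free}}m_c\,\mu_c(\Omega_0)-o(1/S)\Big).$$

The velocities $dz/dt$ have poles only at ramification points, and they become large when $z$ approaches a critical point. We bound the number of poles from below by a Dirichlet integral.

PROOF. Choose test functions $0\le\chi_0,\chi\le1$ on $B$, with $\chi_0=1$ on $\Omega_0$ and $\chi=1$ on $\operatorname{supp}\chi_0$. We work over $\operatorname{supp}\chi$. We choose a small $\delta>0$ first and a large $C_1$ afterwards. Put $k=\lceil\log^2\ell\rceil$ and $R=\lceil100S\rceil$. A quantity is *negligible* if it is $O(\ell^{-N})$ for every $N$. We write $\approx$ for equality up to a negligible error.

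**Step 1: the model near a critical point.** Let $c$ be free, and write $m=m_c$ and $u=u_c$. In the coordinates $(t,u)$, put
$$\tau_j=\|\partial_tf_t^j\|,\qquad\Lambda_j=\|\partial_uf_t^j\|.$$
If $f^\#$ denotes the spherical derivative at the $j$-th iterate, then $\Lambda_{j+1}=f^\#\Lambda_j$ and $\tau_{j+1}=f^\#\tau_j+O(1)$.

For $|u|\le1$, the functions $\tau_k^2$ and $\Lambda_k^2/|u|^{2m}$ are smooth, with $C^2$-norms at most $e^{Ck}$. Denote their values at $u=0$ by $\tau(t)^2$ and $\lambda(t)^2$, and put $\psi=\tau/\lambda$. Up to a factor $e^{O(k)}$, the number $\lambda$ is the product of $\operatorname{dist}(f^j(c),c')^{m_{c'}}$ over $j<k$ and $(j,c')\ne(0,c)$.

Let $\zeta$ be smooth and monotone, with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[4,\infty)$. Define
$$\theta_c=\zeta(\lambda^2e^{2\delta S})\,\zeta(\tau^2),\qquad\vartheta_c=\chi_0\,\zeta(\lambda^2e^{2\delta S}/4)\,\zeta(\tau^2/4),$$
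$$b_c=-\theta_c\log\psi-5S(1-\theta_c).$$
These functions of $t$ have $C^2$-norms at most $e^{10\delta S}$. We have $b_c\le Ck$ everywhere, $b_c\le-\log\psi$ where $\theta_c\ne0$, and $\theta_c=1$ where $\vartheta_c\ne0$. By Lemmas 7.1 and 7.2,
$$\int\chi(1-\theta_c)\,d\mu_c=o(1/S),\qquad\int\vartheta_c\,d\mu_c\ge\mu_c(\Omega_0)-o(1/S).\tag{6}$$

We use two scales, $x_0=S/(4d)$ and $x_1=S/m$. Let $x$ be either of them. Suppose that $\theta_c\neq0$, that $|u|$ is comparable to $e^{-x}$, and that $\tau_j\ge d^{j/10}$ for $k\le j\le R$. The two recurrences show that $\tau_j/\Lambda_j$ changes only by a factor $\approx1$ between $k$ and $R$. Hence
$$\frac{\tau_R}{\Lambda_R}\cdot\frac{|u|^m}\psi\approx1\qquad\text{and}\qquad\Lambda_R\ge e^{4S}.\tag{7}$$

**Step 2: the curve follows the model.** Let $\sigma_x$ be a smooth radial probability form in $u$, with a fixed profile in $\log|u|+x$. We take it supported where $|\log|u|+x|\le2$, and positive where $|\log|u|+x|\le1$. For $z\in Z$, consider the measure $\nu_x=\chi\cdot u(z)^*\sigma_x$ on $A$.

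The slice of $T$ at $u=s$ is $\mu_{a_s}$, whose potential is within $C|s|^\alpha$ of that of $\mu_c$. So for $\|\xi\|_{C^2}\le e^{30\delta S}$, Proposition 6.2(a) gives
$$\int\xi(t)\,d\nu_x\approx\int\chi\xi\,d\mu_c.\tag{8}$$
The analogous formula holds for any other fixed profile.

Call a point of $\operatorname{supp}\nu_x$ *regular* if it has the following properties:

1. $\tau_j\ge2d^{j/10}$ for $k\le j\le R$;
2. $\operatorname{dist}(f^j(z),\operatorname{Crit}f_t)\ge e^{-\delta S}$ for $k\le j\le C_0\log q$;
3. the spherical derivatives of $f^R(z)$, and of all $u_{c'}(z')$ with $z'\in Z$, with respect to $u(z)$ are at most $e^{x+k}$.

The irregular points have negligible $\nu_x$-measure. For the first two conditions, dominate the exceptional set by a smooth function of $(t,u)$ with $C^2$-norm at most $q^C$, and apply Proposition 6.2(a) and Lemma 7.1. For the third, the functions involved have bounded height, hence bounded normalized area. So the squared derivatives have $\nu_x$-integral at most $Ce^{2x}$, and the Markov inequality applies.

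On $A$ we have $d(f^R(z))=\partial_tf^R\,dt+\partial_uf^R\,du$. By (7), at regular points with $\theta_c\ne0$,
$$\Big|\frac{du}{dt}\Big|\cdot\frac{|u|^m}\psi\approx1.\tag{9}$$

**Step 3: only one point is near a critical point.** We claim that the following holds off a set of negligible $\nu_{x_1}$-measure, wherever $\theta_c\ne0$. For every $(z',c')\ne(z,c)$ with $z'\in Z$ and $c'$ free,
$$\theta_{c'}=0\qquad\text{or}\qquad|u_{c'}(z')|\ge e^{-2\delta S}.\tag{10}$$

If $z'=f^s(z)$ with $0\le s<k$, this follows from $\lambda\ge e^{-\delta S}$. If $z=f^s(z')$ with $0<s<k$, it follows from the same bound for $c'$. If $z'=f^s(z)$ with $k\le s\le C_0\log q$, it holds at regular points. There remain two cases: the points are $q$-independent, or $z=f^s(z')$ with $k\le s\le C_0\log q$.

Let $E_t$ be the set of points in $\operatorname{supp}\sigma_{x_1}$ that satisfy condition 1. Let $E'_t$ be the disk $|u_{c'}|\le e^{-2\delta S}$, and put $r=q^{-1/10}$. In both cases,
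$$P_t(z\in E_t,\ z'\in E_t')\le\eta\,P_t(z\in E_t^{2r})+\epsilon(t),\tag{11}$$
where $\eta$ is negligible and $\int\chi\epsilon\,dA\le q^{-1/30}$. For independent points, this follows from the two parts of Proposition 6.2.

In the other case, let $\xi$ and $\xi'$ be cutoffs for $E_t$ and $E_t'$, at scales $r$ and $e^{-2\delta S}$. Apply Proposition 6.2(a) to $z'$ and $(\xi\circ f^s)\xi'$. The $\mu_t$-integral of this function is that of $\xi\cdot d^{-s}f^s_*\xi'$, and
$$d^{-s}f^s_*\xi'(y)=\int\xi'\,d\mu_t-d^{-s}\int g_t(y,f^s(\cdot))\,dd^c\xi'.$$
By exponential integrability of $g_t$ and Jensen's inequality, the last term exceeds $d^{-s/2}$ in absolute value only on a set of $\mu_t$-measure $C\exp(-\gamma d^{s/2})\le e^{-\ell}$. Another application of Proposition 6.2(a) gives (11).

It remains to pass from area to $\nu_{x_1}$. Put $W=\psi^2e^{2S+2x_1}$ where $\theta_c\ne0$, and $W=0$ elsewhere, so that $W\le e^{5S}$. By (9), $\nu_{x_1}\le C\chi W\,dA$ at regular points with $\theta_c\ne0$. Conversely, (7) holds on all of $E_t^{2r}$ because $C_1$ is large. On sheets with $z\in E_t^{2r}$, the inequality $\tau_R|dt|\le\Lambda_R|du|+\|d(f^R(z))\|$ thus gives
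$$W\,dA\le Ce^{2x_1}|du|^2+\|d(f^R(z))\|^2.$$
The right side has bounded integral over these sheets. Hence $\int\chi W\,P_t(z\in E_t^{2r})\,dA\le C$. Multiplying (11) by $\chi W$ and integrating proves the claim.

**Step 4: a function with poles at the ramification points.** Let
$$p(u)=40d\int\log|1-u/s|\,\sigma_{x_0}(s).$$
This function is non-negative and vanishes for $|u|\le e^{-x_0-2}$. It is at least $40d(\log|u|+x_0-2)$. For $z\in Z$ and free $c$, put
$$H_{z,c}=e^{2(b_c-S-p(u_c(z)))}\Big|\frac{du_c(z)}{dt}\Big|^2,\qquad H=\sum_{z,c}H_{z,c},\qquad U=\tfrac12\log H.$$
The factor $e^{-2p}$ removes the poles of $u_c(z)$. Since these functions have bounded normalized area, $\int_AH\,dA\le e^{-S}$ over $\operatorname{supp}\chi$.

Near a point $P\in A$ with local coordinate $y$, the function $U$ is $-j\log|y|$ plus a smooth function, for an integer $j\le e_P-1$. Away from the finitely many points with $j\ne0$, convexity of the logarithm of a sum of exponentials gives
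$$dd^cU\ge-\sum_{z,c}\frac{H_{z,c}}H\big(Ce^{10\delta S}dA+40d\cdot u_c(z)^*\sigma_{x_0}\big).$$

Fix a smooth monotone function $\phi$ with $\phi=0$ on $(-\infty,0]$ and $\phi=1$ on $[1,\infty)$. Put $\kappa=\int\phi'^2$. Define $\Psi$ by $\Psi''=\phi'^2$ and $\Psi=0$ on $(-\infty,0]$. Stokes' formula for $\chi\Psi'(U)d^cU$ gives
$$\int_A\chi\,d\phi(U)\wedge d^c\phi(U)\le\kappa\operatorname{ram}K(Z)-\int_A\chi\Psi'(U)\,dd^cU+\int_A\Psi(U)\,dd^c\chi,$$
where the middle integral omits the singular points.

We have $\Psi(U)\le\kappa H$ and $\Psi'(U)H_{z,c}/H\le\kappa\min(1,H_{z,c})$. So the last integral and the terms with $dA$ are negligible. At regular points of scale $x_0$ with $\theta_c\neq0$, formula (9) gives $H_{z,c}\le e^{-S}$. By (6) and (8), it follows that $\int\min(1,H_{z,c})\,d\nu_{x_0}=o(1/S)$. Therefore
$$\int_A\chi\,d\phi(U)\wedge d^c\phi(U)\le\kappa\operatorname{ram}K(Z)+|Z|\,o(1/S).\tag{12}$$

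**Step 5: comparison with the model.** Put
$$V_{z,c}=-m_c\log|u_c(z)|-S,\qquad\Phi=\sum_{z,c}\vartheta_c\,\phi(V_{z,c}).$$
The Dirichlet integral of $\phi(U)-\Phi$, weighted by $\chi$, is non-negative. So the left side of (12) is at least
$$-\int_A(2\phi(U)-\Phi)\,dd^c\Phi.$$

By Proposition 6.2(a), the set where $\phi(V_{z,c})\ne0$ has $dA$-area at most $e^{-\gamma S}$, with $\gamma$ independent of $\delta$. Also, $\phi(V_{z,c})$ has bounded Dirichlet integral. Hence the terms that involve derivatives of $\vartheta_c$ are negligible. The remaining terms are $\vartheta_c\,dd^c\phi(V_{z,c})$, and these are dominated by $C\nu_{x_1}$.

Consider a regular point of scale $x_1$ where $\vartheta_c\ne0$ and (10) holds. By (9), $H_{z,c}\approx e^{2V_{z,c}}$. By condition 3, every $u_{c'}(z')$ has spherical $t$-derivative at most $e^{3S}$. For $(z',c')\ne(z,c)$, (10) gives $b_{c'}=-5S$ or $p(u_{c'}(z'))\ge9S$. So all other $H_{z',c'}$ are negligible, and all other summands of $\Phi$ vanish. Thus
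$$2\phi(U)-\Phi\approx(2-\vartheta_c)\,\phi(V_{z,c}).$$
Elsewhere this difference is $O(|Z|)$, so the exceptional set contributes a negligible amount.

The radial form $-\phi(V)\,dd^c\phi(V)$ has total integral $m_c\kappa$. By (8), the pair $(z,c)$ therefore contributes, up to a negligible error,
$$m_c\kappa\int\vartheta_c(2-\vartheta_c)\,d\mu_c\ \ge\ m_c\kappa\int\vartheta_c\,d\mu_c.$$
Together with (6) and (12), this proves the proposition. ∎

## 9. Proofs about Galois Groups

PROOF OF THEOREM 3.2 (Degrees of periodic points). Fix a small $\varepsilon>0$ and a sequence of tuples with $n\to\infty$. It suffices to prove the assertions, with errors $O(\varepsilon)$ in the exponent and in the genus, along a subsequence.

A non-preperiodic critical point meets the critical set only during a bounded number $j_0$ of steps. So for $j<p-j_0$, its $j$-th preimages are free critical points of $f^p$. The free critical points of $f^p$ thus have total height at least $(p-j_0)L$, counted with multiplicity. Fix $p>j_0/\varepsilon$.

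Extend $K$ and shrink $B$ so that $f$ and $f^p$ are prepared. This can only decrease degrees over $K^{\rm ur}$. It multiplies $L$ and the ratio of genus to degree by the same factor, up to a bounded error. So it suffices to treat the new family.

Let $e^\ell$ be the least degree of the points $z^a$. By Theorem 2.1, $\ell\to\infty$, and clearly $\ell=O(n)$. Put
$$n'=\min((1-\varepsilon)n,\ 3\ell),\qquad S=\ell^{1/3},$$
and let $q$ be a power of $d^p$ with $\log q\sim\sqrt\ell$.

Let $Z$ consist of the points $f^i(z^a)$ with $0\le i<n'$ and $p\mid i$ that remain after the deletion in Corollary 5.3. Then $|Z|=rn'/p-O(\sqrt\ell)$. If two of these points are related by $s=O(\log q)$ steps of $f$, then $s$ is the difference of their indices, because $n'\le(1-\varepsilon)n$. So $p$ divides $s$.

After a conjugation, Proposition 8.1 applies to $f^p$. Choose $\Omega_0$ to carry almost all of the bifurcation measures. By Theorem 2.1,
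$$\operatorname{ram}K(z^1,\dots,z^r)\ge(1-3\varepsilon)\,rn'L.$$
Now adjoin the points one at a time to a sufficiently large finite extension inside $K^{\rm ur}$. Proposition 4.1 gives
$$(1-3\varepsilon)\,rn'L\le(L+\varepsilon)\log_d[K^{\rm ur}(z^1,\dots,z^r):K^{\rm ur}]+C.$$

For $r=1$, the logarithm on the right is at most $\ell/\log2$. This rules out $n'=3\ell$, so $n'=(1-\varepsilon)n$, and the case $r=1$ is proved. It follows that $\ell\ge n/2$ for large $n$. Hence $n'=(1-\varepsilon)n$ for every $r$.

For $r=1$, the two bounds also give $\operatorname{ram}K(z^1)=(1+O(\varepsilon))nL$. The genus follows from Riemann–Hurwitz. ∎

PROOF OF THEOREM 3.3 (Galois groups are asymptotically maximal). Let $G^0$ be the Galois group over $K^{\rm ur}$, acting on the cycles, and let $O_i$ be its orbits. This group is generated by the local monodromies at points of $B$. A rational map has at most $2d-2$ cycles of parabolic petals, and a parabolic cycle with $\nu$ cycles of petals is the limit of at most $\nu+1$ cycles of period $n$. So each generator moves at most $4d-4$ cycles.

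By Theorem 3.2, each $O_i$ has size $d^{\,n-o(n)}$. By the case $r=2$, the same holds for every orbit of the stabilizer of a cycle on the remaining cycles. So a block of imprimitivity with more than one element is too large to be moved by a generator. Thus $G^0$ is primitive on each $O_i$.

By a theorem of Jordan [DM, Section 3.3], a primitive group of large degree that contains a non-trivial element of bounded support contains the alternating group. The commutator subgroup of $G^0$ is therefore a subdirect product of the groups $\operatorname{Alt}(O_i)$. If it were not the full product, two factors would be linked by an isomorphism. The stabilizer of a cycle in one of the two classes would then have an orbit of size at most $4$ in the other, which is impossible.

Finally, $\sum_i\log(|O_i|!/2)=(1-o(1))N_n\,n\log d$. ∎

PROOF OF THEOREM 3.4 (Irreducibility). Extend $K$ so that it contains the critical points. Then $f$ is prepared, with $u_c=z-c$, and no shrinking of $B$ is needed.

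At a puncture $v$, write $\rho=\rho_v$. The preimage of the disk $\mathcal D=\{|z|\le\rho\}$ consists of $d$ disks at mutual distance $\rho$. Each is mapped bijectively onto $\mathcal D$, with expansion $\rho^{d-1}$. The critical points lie in $\mathcal D$, and the critical values have absolute value $\rho^d$. So all critical points are free, their bifurcation measures have compact support, and $L=(d-1)\sum_{v\notin B}\log\rho_v$.

*The family is asymmetric.* Let $X$ be a non-constant polynomial that commutes with an iterate $f^i$, and let $d^{j-1}<\deg X\le d^j$. Then $X^{-1}(\mathcal D)$ is the set where the escape rate is at most $\log\rho/\deg X$. This set consists of $d^j$ disks, so $\deg X=d^j$. In the Böttcher coordinate $z+O(1/z)$ the map $X$ is a monomial, which gives $X=\zeta f^j$ for a root of unity $\zeta$. The rotation by $\zeta$ commutes with $f^i$, so $f(\zeta z)=\zeta^df(z)$ and $\zeta^{d^i}=\zeta$. Since $f$ has simple roots, either $\zeta^d=1$ or $\zeta^d=\zeta$. In the first case $\zeta=1$, and in the second our hypothesis gives $\zeta=1$.

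*Almost all collisions are ramified.* Let $z$ have large period $n$, and let $Z$ be its cycle. By Theorem 3.2 we may take $\ell=0.9\,n\log d$. After a conjugation, choose $\Omega_0$ to contain the supports of all $\mu_c$, and let $C_1\ge20$ be the constant of Proposition 8.1 for $C_0=8$. Let $q$ be the greatest power of $d$ with $\log q\le\ell/C_1$, and put $S=\log q/C_1$.

If $s\le n/2$ and $d^s>q^5$, then a curve of bidegree at most $(q^5,q^5)$ meets the graph of $f^s$ in at most $q^5(d^s+1)<e^\ell$ points. So any two points of $Z$ that are $s$ steps apart are $q$-independent. Since $S$ is comparable to $n$, Proposition 8.1 gives
$$\operatorname{ram}K(z)\ge nL-o(1).$$

Let $O$ be the set of conjugates of $z$ over $K^{\rm ur}$, and let $O'$ be the set of the other roots of $f^n(z)-z$. For $a\in O$, the product of $a-b$ over all roots $b\ne a$ is $(f^n)'(a)-1$. It has absolute value $\rho_v^{(d-1)n}$ at each puncture, and hence $nL$ zeros on $B$. The first inequality in (3) now gives
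$$\sum_{v\notin B}\ \sum_{a\in O,\,b\in O'}\log|a-b|_v=-\sum_{v\in B}\ \sum_{a\in O,\,b\in O'}\log|a-b|_v\le(nL-\operatorname{ram}K(z))\,|O|=o(|O|).\tag{13}$$

*Different components must collide.* At a puncture, the roots correspond to the $d^n$ itineraries of length $n$. If two itineraries agree in exactly the first $j$ symbols, then $|a-b|=\rho^{1-(d-1)j}$. The $d^j$ cylinders of length $j$ have equal size. By concavity, at most $d^{-j}|O||O'|$ pairs in $O\times O'$ lie in a common cylinder. Hence
$$\sum_{a\in O,\,b\in O'}\log|a-b|_v\ge|O||O'|\Big(1-(d-1)\sum_{j=1}^{n-1}d^{-j}\Big)\log\rho=d^{1-n}|O||O'|\log\rho.$$

Comparing with (13), we obtain $|O'|=o(d^n)$. So for large $n$, every Galois orbit of points of period $n$ contains more than half of all roots, and there is only one. This holds over $K^{\rm ur}$, so Theorem 3.3 has a single class. ∎

**Remark on the General Case.** The error $o(n)$ in Theorem 3.2 reflects, among other things, that the bifurcation measures may accumulate at the punctures, where our estimates are not uniform. The last step in the proof of Theorem 3.4 also uses the shape of the Julia sets at the punctures. We do not know whether every asymmetric family has boundedly many components in each period.
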